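\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemm}{Lemma}
\newtheorem*{keylem}{Key Lemma}
\newtheorem{coro}{Corollary}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem{rem}{Remark}
\newtheorem{agree}{Convention}

\title[Bypasses for a braid axis]{Bypasses for a braid axis. Proof of the Malyutin--Netsvetaev conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\beta$ be a braid on $n\geqslant4$ strands with fractional Dehn twist coefficient $c$. We prove that if $|c|>n-1$, then every $n$-strand braid with the same closure is conjugate to $\beta$. This establishes the conjecture of Malyutin and Netsvetaev that $n$ full twists suffice for a braid to be determined by its closure. We also prove that if $|c|>n-2$, then the braid index and the bridge number of the closure are both equal to $n$. The latter bound is sharp. As an application, for $|c|>n-1$ the closure has a unique transversal representative of maximal self-linking number.
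\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A link is the closure of infinitely many braids, and even those with the fewest strands need not be conjugate. The subject of this paper is the question of how strongly a braid must be twisted for this ambiguity to disappear.

A.~Malyutin and N.~Netsvetaev~\cite{MN} showed that for every $n$ there is a number $r(n)$ with the following property. If a braid $\beta\in B_n$ is greater than $\Delta^{2r(n)}$ or less than $\Delta^{-2r(n)}$ in the Dehornoy order, where $\Delta^2$ is the full twist, then its closure has braid index $n$ and is represented by a single conjugacy class of $B_n$. Their proof rests on the Markov theorem without stabilization of J.~Birman and W.~Menasco~\cite{MTWS} and gives no value of $r(n)$ for $n\geqslant4$. They conjectured that one can take $r(n)=n$; see also~\cite{Ito}. For $n\leqslant3$ this follows from the classification of closed $3$-braids~\cite{BM3}.

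P.~Feller and D.~Hubbard~\cite{FH} proved the part of the conjecture that concerns the braid index. Using the concordance invariant $\Upsilon$, they showed that the index is $n$ whenever the fractional Dehn twist coefficient satisfies $|c(\beta)|>n-1$. They also showed that this fails for $|c(\beta)|=n-2$. Their method does not address uniqueness, the range between the two bounds, or the bridge number. For positive braids that contain a full twist and close up to a knot, the bridge number was computed by S.~Krishna and H.~Morton~\cite{KM}.

We answer these three questions for all $n\geqslant4$. Uniqueness holds for $|c(\beta)|>n-1$, which completes the proof of the conjecture. The braid index is $n$ already for $|c(\beta)|>n-2$, and so is the bridge number.

Our scheme resembles the proof of Jones' conjecture by I.~Dynnikov and M.~Prasolov~\cite{DP}. There a simplification is encoded by a \emph{bypass}, an arc that cobounds a half-disc with an arc of the link. Simplifications are of two types that do not obstruct each other, and an Euler characteristic count for the open book foliation shows that the process cannot get stuck. We work with the \emph{axis} of the braid, which we simplify with respect to a bridge sphere coming from another presentation of the link. Bypasses for the axis are again of two independent types. If the simplification gets stuck, then counting the singularities of the foliation bounds the twisting. So the axis of a sufficiently twisted braid can be moved onto the sphere, where it is compared with the axis of any other braid. The commutation theorem of~\cite{DP} then converts uniqueness for braids into uniqueness for transversal links.

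Several other ingredients are known. In our setting the independence of the two types is elementary: it is D.~Gabai's thin position argument~\cite{Gab}. The use of a two-parameter family of intersections goes back to H.~Rubinstein and M.~Scharlemann~\cite{RS}, and the principle that the core of a long Dehn filling can be put on a splitting surface to Y.~Rieck~\cite{Rie}. Estimates of twisting by the singularities of an essential foliation are due to T.~Ito~\cite{Ito} and to Ito and K.~Kawamuro~\cite{IK}. What we add is an estimate that works for bridge spheres, which are compressible, an analysis of its borderline case, which yields the sharp constant, and the comparison of two axes on one sphere.

\begin{agree}
All links are oriented and lie in $S^3$. Throughout the paper $\beta$ is a braid on $n\geqslant2$ strands, $K$ is its closure, and $A$ is its axis. The points at which $K$ meets a surface are called the \emph{punctures} of the surface.
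\end{agree}

\section{Closed braids}

\subsection{The twist coefficient}
The axis $A$ is the common boundary of a family of discs $P_\theta$, $\theta\in\mathbb R/2\pi\mathbb Z$, called \emph{pages}. The link $K$ is transverse to the pages and meets each of them in $n$ points of the same sign.

Put $F=P_0\setminus K$. For $\theta\in\mathbb R$ we identify $P_\theta\setminus K$ with $F$, continuously in $\theta$ and identically on $A$. A subset of a page that is identified with $Y\subset F$ at time $\theta$ is identified with $\varphi(Y)$ at time $\theta+2\pi$. Here $\varphi$ is a homeomorphism of $F$ that is identical on $\partial F$ and represents $\beta^{\pm1}$.

The boundary components of the universal cover $\widetilde F$ will be called \emph{lines}. They carry a circular order, which is preserved by deck transformations. Fix a line $L_0$ and a generator $T$ of its stabilizer, and orient $L_0$ in the direction in which $T$ moves it. The circular order induces a linear order on the remaining lines. We choose its direction so that the following holds.

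\begin{enumerate}
\item[(O)] If two arcs in $\widetilde F$ have disjoint interiors, start at points $p<p'$ of $L_0$, and end on lines $X,X'\ne L_0$, respectively, then $X\leqslant X'$.
\end{enumerate}

The lift of $\varphi$ that fixes $L_0$ pointwise is also denoted by $\varphi$. It preserves the order and commutes with $T$. The translation number
$$\tau=\lim_{N\to\infty}\frac1N\max\{j\,;\ T^jX\leqslant\varphi^NX\}$$
does not depend on the line $X\ne L_0$. Up to a sign convention, it is the \emph{fractional Dehn twist coefficient} $c(\beta)$, see~\cite{Mal,IK}. Replacing $\theta$ by $-\theta$ inverts $\varphi$, so we may and do assume that $\tau=|c(\beta)|$. The only property of $\tau$ that the proofs require is immediate from the definition:
\begin{equation}\label{criterion}
\text{if }\varphi X\leqslant T^jX\text{ for some line }X\ne L_0,\text{ then }\tau\leqslant j.
\end{equation}

Our main results are the following two theorems. Bridge spheres and the bridge number are recalled in Section~\ref{spheres}.

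\begin{theo}\label{index}
Let $n\geqslant4$ and $|c(\beta)|>2$. Then the bridge number of $K$ is at least $\min(n,|c(\beta)|+1)$. In particular, if $|c(\beta)|>n-2$, then the bridge number and the braid index of $K$ are equal to $n$.
\end{theo}

\begin{theo}\label{unique}
Let $n\geqslant4$ and $|c(\beta)|>n-1$. Then every braid in $B_n$ whose closure is equivalent to $K$ is conjugate to $\beta$.
\end{theo}

Theorem~\ref{index} is proved in Sections~\ref{bypasses} and~\ref{keyproof}, and Theorem~\ref{unique} in Section~\ref{applications}.

\begin{rem}
The braid
$$\beta_{n,m}=(\sigma_1\cdots\sigma_{n-1}\sigma_{n-1}\cdots\sigma_1)^{m-1}\sigma_1\cdots\sigma_{n-1}\in B_n$$
has twist coefficient $m-1$ and the same closure as $\beta_{m,n}\in B_m$, see~\cite{FH}. So the estimate in Theorem~\ref{index} is attained, and the inequality $|c(\beta)|>n-2$ cannot be made non-strict.
\end{rem}

\subsection{Arc systems}
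A properly embedded arc in $F$ with endpoints on $\partial F$ is \emph{inessential} if it cuts off a disc without punctures, and \emph{essential} otherwise. An arc is essential if and only if its lifts join distinct lines.

Let $Y$ be a system of $k$ disjoint arcs in $F$. Number the preimages of its endpoints in $L_0$ in increasing order as $v_i$, $i\in\mathbb Z$, so that $v_{i+2k}=Tv_i$.

\begin{defi}
If the lift that starts at $v_i$ covers an essential arc of $Y$, then the line on which it ends is called the \emph{$i$th position} of $Y$ and is denoted by $x_i(Y)$.
\end{defi}

Whenever the positions are defined, $x_i(Y)$ is non-decreasing in $i$, and
$$x_{i+2k}(Y)=Tx_i(Y),\qquad x_i(\varphi(Y))=\varphi x_i(Y).$$
We call two systems $Y$ and $Y'$ with the same set of endpoints \emph{adjacent} if their interiors can be made disjoint by an isotopy fixing the endpoints. For adjacent systems, (O) gives
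\begin{equation}\label{step}
x_i(Y')\leqslant x_j(Y)\quad\text{whenever $i<j$ and both sides are defined.}
\end{equation}

\section{Bridge spheres}\label{spheres}

\begin{defi}
An \emph{$m$-bridge sphere} for $K$ is a sphere $H$ transverse to $K$ that divides $S^3$ into two balls, each of which meets $K$ in $m$ arcs that are simultaneously parallel to the boundary. The least possible $m$ is the \emph{bridge number} of $K$.
\end{defi}

An $m$-bridge sphere has $m$ punctures of each sign, and it can be perturbed into an $(m+1)$-bridge sphere. The union $P_0\cup P_\pi$ is an $n$-bridge sphere, which we call \emph{standard}. Thus the bridge number does not exceed the braid index.

Each of the two balls contains a tree whose complement in the ball is a collar of $H$ in which $K$ is vertical. A knot in general position misses these trees. Therefore any knot in $S^3\setminus K$ can be isotoped, in the complement of $K$, into a collar $H\times(-1,1)$ that meets $K$ in $2m$ vertical arcs.

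We will need the uniqueness of the fiber of a fibration in the following form.

\begin{prop}[see \cite{Thu,Wal}]\label{fiber}
Let two discs with boundary $A$ have disjoint interiors, and let each of them meet $K$ transversely in exactly $n$ points. Then an isotopy of $S^3$ preserving $K$ and $A$ takes them to $P_0$ and $P_\pi$.
\end{prop}

Indeed, in the exterior of $K\cup A$ each disc gives a surface with the homology class and the Euler characteristic of the fiber. The first is then isotopic to a fiber, and the second is isotopic to a level of the complementary product. The same fact shows that the oriented link $K\cup A$, with the component $A$ distinguished, determines the conjugacy class of $\beta$.

\section{Bypasses}\label{bypasses}

\subsection{Bypasses for the axis}
Let $S$ be a sphere transverse to $K$ and $A$. The points of $S\cap A$ are its \emph{vertices}. The punctures of $S$ and the critical points of $\theta|_{S\setminus A}$ are its \emph{special points}. We call $S$ \emph{generic} if the critical points are non-degenerate and are not punctures, and no two special points lie in the same page.

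A page without special points is called \emph{regular}. It meets $S$ in disjoint circles and arcs, and each vertex is an endpoint of exactly one of the arcs. The arcs obtained in this way from all regular pages will be called the \emph{arcs of $S$}.

\begin{defi}
A \emph{bypass} for $A$ along $S$ is a disc $E$ in a page such that:
\begin{enumerate}
\item[(B1)] $E$ is disjoint from $K$;
\item[(B2)] $\partial E=\alpha\cup\gamma$, where $\alpha=E\cap A$ is an arc that meets $S$ only at its endpoints, and $\gamma$ is an arc in $S$;
\item[(B3)] the page is transverse to $S$ along $\gamma$.
\end{enumerate}
The interior of $E$ is allowed to meet $S$.
\end{defi}

By (B3), a bypass survives a small change of the page or of the sphere. If $S$ has an inessential arc, then an outermost arc in the disc that it cuts off bounds a bypass. So there is no bypass along $S$ if and only if all arcs of $S$ are essential.

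\subsection{Two types of bypasses}
Let $H$ be a bridge sphere. Take a collar $H\times(-1,1)$ as in Section~\ref{spheres}, denote the projection to the second factor by $h$, and put $S_t=h^{-1}(t)$.

Consider the knots in the collar that are isotopic to $A$ in $S^3\setminus K$ and on which $h$ is a Morse function with distinct critical values. The \emph{complexity} of such a knot is the pair consisting of the number of critical points and the number of pairs (a minimum, a maximum) in which the minimum is the lower point. Complexities are ordered lexicographically. By an isotopy of $S^3$ that fixes $K$ and carries the pages along, we can move $A$ to a knot of the least complexity. We then say that $A$ is \emph{thin}.

A bypass along $S_t$ is \emph{lower} or \emph{upper} according as its arc $\alpha$ lies below or above $S_t$. Simplifications of these two types can be performed simultaneously, and this has the following consequence, as in~\cite{Gab}.

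\begin{lemm}\label{independent}
Let $A$ be thin, and let there be both a lower and an upper bypass along $S_t$. Then $A$ is isotopic in $S^3\setminus K$ to a simple closed curve on $H$.
\end{lemm}

\begin{proof}
Let the lower bypass be bounded by $\alpha\cup\gamma$, and the upper one by $\alpha'\cup\gamma'$. We may assume that they lie in different pages, so that they meet only at the common endpoints of $\alpha$ and $\alpha'$. Replacing $\alpha$ by $\gamma$ and $\alpha'$ by $\gamma'$ is then an isotopy of $A$ in $S^3\setminus K$. If there are two common endpoints, the result is a simple closed curve on $S_t$, and we are done.

Suppose there is one common endpoint. The new knot leaves the horizontal arc $\gamma\cup\gamma'$ upward at one end and downward at the other. After tilting this arc we get a knot with fewer critical points than $A$.

Suppose there is none. Perturb the new knot so that $\gamma$ gives one minimum slightly above $S_t$, and $\gamma'$ gives one maximum slightly below $S_t$. If $\alpha$ or $\alpha'$ had more than one critical point, then the number of critical points has dropped. Otherwise a minimum has been raised and a maximum lowered past each other, and the second entry of the complexity has dropped. Both cases contradict thinness.
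\end{proof}

\subsection{The Key Lemma and its corollaries}

\begin{keylem}
Let $n\geqslant4$, $m\geqslant3$, and $|c(\beta)|>m-1$. Then, for every $m$-bridge sphere $H$, the axis $A$ is isotopic in $S^3\setminus K$ to a simple closed curve on $H$.
\end{keylem}

We postpone the proof to the next section and first draw the consequences for bridge spheres.

\begin{proof}[Proof of Theorem~\ref{index}]
Suppose that the bridge number $b$ is less than both $n$ and $|c(\beta)|+1$. Put $m=\max(b,3)$. Then $m<n$ and $|c(\beta)|>m-1$, so $A$ can be moved onto an $m$-bridge sphere. There it bounds a disc with at most $m$ punctures of each sign. This is impossible, because the linking number of $A$ and $K$ is $n$.
\end{proof}

\begin{coro}\label{standard}
If $n\geqslant4$ and $|c(\beta)|>n-1$, then every $n$-bridge sphere is taken to the standard one by an isotopy of $S^3$ preserving $K$.
\end{coro}

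\begin{proof}
By the Key Lemma we may assume that the sphere contains $A$. Since the linking number is $n$, the axis separates the $n$ positive punctures from the $n$ negative ones. It remains to apply Proposition~\ref{fiber}.
\end{proof}

\section{Proof of the Key Lemma}\label{keyproof}

Throughout this section $n\geqslant4$, $m\geqslant3$, and $\tau>m-1$. The argument has four steps.
\begin{itemize}
\item We count the changes that the arcs of a generic sphere undergo while the page makes a full turn.
\item We compare this count with $\tau$. A sphere without bypasses turns out to have only two vertices, and its changes must alternate in direction.
\item If the Key Lemma fails, then there is a closed interval of levels without bypasses, with lower bypasses just below it and upper bypasses just above it.
\item We examine the ends of the interval and reach a contradiction, first when it has positive length and then when it is a point.
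\end{itemize}

\subsection{Counting the changes}
Let $S$ be a generic sphere with $2m$ punctures. Consider the equivalence relation on its vertices generated by being the two endpoints of an arc of $S$. Its classes will be called \emph{blocks}. Fix a block, and let $2k$ be the number of its vertices. In every regular page $P_\theta$, the arcs with endpoints in the block form a system $Y_\theta$ of $k$ arcs.

The isotopy class of $Y_\theta$ in $F$ can change only when $\theta$ passes one of the following:
\begin{enumerate}
\item[(a)] a saddle at which two different arcs are reconnected;
\item[(b)] a puncture through which an arc passes;
\item[(c)] a saddle at which an arc absorbs or emits a circle.
\end{enumerate}
We assign \emph{weight} $1$ to an event of type~(b). The weight of an event of type~(c) is the number of punctures enclosed by the circle in its page. An event of weight $0$ does not change the isotopy class. An event of type (b) or~(c) with positive weight is called a \emph{passage}. At a passage one arc is pushed to one of its sides, across as many punctures as the weight.

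Reconnections and passages are together called \emph{changes}. The systems just before and just after a change are adjacent. For a passage this has just been said. For a reconnection, the two new arcs can be drawn along the boundary of a regular neighborhood of the union of the two old arcs and the core of the band that joins them.

\begin{lemm}\label{count}
During one turn a block with $2k$ vertices undergoes exactly $2k-2$ reconnections, and the total weight of its passages is at most $2m$.
\end{lemm}

\begin{proof}
Take the union, over all pages $P_\theta$, of those components of $S\cap P_\theta$ that contain a vertex of the block. For each event of type~(c) add a thin annulus filled by the circles that are about to be absorbed or have just been emitted. We obtain a compact connected surface $U\subset S$ whose boundary circles correspond to the events of type~(c). Let $r$ be their number, and let $s$ be the number of reconnections.

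The pages cut out a foliation on $U$ that is tangent to the boundary. It has $2k$ radial singularities and $s+r$ saddles. Since $U$ is planar, we have $2k-s-r=\chi(U)=2-r$. Hence $s=2k-2$.

The complement $S\setminus U$ consists of $r$ disjoint discs. If an event of type~(c) has weight $w$, then the corresponding circle has linking number $\pm w$ with $K$, so its disc contains at least $w$ punctures. The events of type~(b) correspond to the punctures in $U$. This proves the second claim.
\end{proof}

\subsection{Spheres without bypasses}
We keep the notation of the previous subsection.

\begin{lemm}\label{two}
Suppose that all arcs of $Y_\theta$ are essential, except possibly for $\theta$ in one interval between consecutive non-regular pages, where at least one of them is essential. Then $k=1$.
\end{lemm}

\begin{proof}
Start in the exceptional interval, or anywhere if there is none. Let $Y^0,Y^1,\dots,Y^N=\varphi(Y^0)$ be the systems separated by the successive changes during one turn. We have $N>0$ since $\tau>0$. Suppose that $k\geqslant2$. Then $(k-1)(m-2)\geqslant1$, and Lemma~\ref{count} gives
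$$N\leqslant2m+2k-2\leqslant2k(m-1).$$
Choose $i$ such that $x_i(Y^0)$ is defined. All positions of $Y^1,\dots,Y^{N-1}$ are defined, so~\eqref{step} yields
$$\varphi x_i(Y^0)=x_i(Y^N)\leqslant x_{i+N-1}(Y^1)\leqslant x_{i+2k(m-1)}(Y^0)=T^{m-1}x_i(Y^0).$$
By~\eqref{criterion} this contradicts $\tau>m-1$.
\end{proof}

If $k=1$, then the single arc $Y_\theta$ divides the page into two parts. Let $q(\theta)$ be the number of punctures in the part adjacent to the image of $[v_1,v_2]$. At a passage $q$ jumps by plus or minus the weight. By Lemma~\ref{count},
\begin{equation}\label{variation}
\text{the total variation of $q$ over one turn is at most $2m$.}
\end{equation}

\begin{lemm}\label{alternate}
Suppose that $S$ meets $A$ and that there is no bypass along $S$. Then $S$ has exactly two vertices. The function $q$ takes exactly two values, which are consecutive integers, and it makes $2m$ jumps during one turn.
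\end{lemm}

\begin{proof}
Take any block. By Lemma~\ref{two} it has two vertices. When $q$ increases, the new arc lies in the part that is adjacent to the image of $[v_0,v_1]$. So the positions $x_i$ with odd $i$ do not increase. Likewise, when $q$ decreases, the positions with even $i$ do not increase.

Divide the cyclic sequence of passages into maximal runs along which $q$ is monotone. Their number is even, say $2p$. Let $Y$ and $Y'$ be the systems before and after a run. For every $i$, one of the inequalities $x_i(Y')\leqslant x_i(Y)$ and $x_{i+1}(Y')\leqslant x_{i+1}(Y)$ holds, and either of them implies $x_i(Y')\leqslant x_{i+1}(Y)$. Over a full turn we get
$$\varphi x_i(Y)\leqslant x_{i+2p}(Y)=T^px_i(Y).$$
Hence $p\geqslant\tau>m-1$, and so $p\geqslant m$. By~\eqref{variation} there are exactly $2m$ passages, all of weight one, and they alternate in direction.

It remains to show that there is only one block. Let $U$ be the surface from the proof of Lemma~\ref{count}. Each of the $2m$ passages accounts for at least one puncture, so every disc of $S\setminus U$ contains at most one puncture. The surface $U'$ of another block would lie in one of these discs, say $D$. The connected set $S\setminus D$ would lie in a single disc of $S\setminus U'$. So the second block would have at most two passages: one for that disc, and one for the puncture in $D$. But we have shown that every block has $2m$ passages.
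\end{proof}

\subsection{Moving the sphere}\label{moving}
Suppose that the conclusion of the Key Lemma fails for $H$. Make $A$ thin. Choose consecutive critical values of $h|_A$ such that the smaller one is attained at a minimum and the larger one at a maximum.

On a page that leaves the minimum in an upward direction, $h$ has a strict local minimum at this boundary point. So there is a small lower bypass along every level slightly above the minimum. Similarly, there is an upper bypass along every level slightly below the maximum. We obtain a segment $[t_0,t_1]$ of regular values of $h|_A$ with a lower bypass along $S_{t_0}$ and an upper one along $S_{t_1}$.

Perturb $\theta$ slightly, away from $A$, so that the family of functions $\theta|_{S_t}$, $t\in[t_0,t_1]$, is in general position. Then $S_t$ is generic for all but finitely many $t$. At each exceptional $t$ exactly one of the following happens: a center and a saddle are born or cancel, or the $\theta$-values of two special points cross transversely.

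The set of $t\in[t_0,t_1]$ with a lower bypass and the set with an upper bypass are open. They are disjoint by Lemma~\ref{independent}. Let $t_-$ be the supremum of the first set, and let $t_+$ be the infimum of the part of the second set that lies above $t_-$. Then there is no bypass along $S_t$ for $t\in[t_-,t_+]$. There are generic levels with a lower bypass arbitrarily close to $t_-$ from below, and generic levels with an upper bypass arbitrarily close to $t_+$ from above.

Consider a level $t$ close to $t_-$. Near a page that is regular for $S_{t_-}$, the arcs of $S_t$ are isotopic to those of $S_{t_-}$. Near a page that contains a single non-degenerate special point of $S_{t_-}$, they are isotopic to the arcs of $S_{t_-}$ on one of the two sides of that page. All these arcs are essential. Therefore $t_-$ is exceptional, and inessential arcs of $S_t$ occur only in the short $\theta$-interval between two special points whose pages merge as $t\to t_-$. Every inessential arc is changed at both of these points. In particular, neither point is a center, so we are dealing with a crossing. The same applies to $t_+$.

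\subsection{The case $t_-<t_+$}
By Lemma~\ref{alternate} the spheres $S_t$ have two vertices. Let $q_t(\theta)$ count the punctures in the part of the page adjacent to the arc of $A$ that lies below $S_t$. For generic $t\in(t_-,t_+)$ the function $q_t$ makes $2m$ jumps between two values $a$ and $a+1$.

When $t$ passes an exceptional value, the sequence of values of $q_t$ is unchanged outside a short $\theta$-interval that contains at most two special points. So at least $2m-2$ of the jumps persist. It follows that $a$ does not depend on $t$.

Take a generic level $t$ slightly below $t_-$ with a lower bypass. Outside the short interval, $q_t$ takes the values $a$ and $a+1$ and has variation at least $2m-2$. Inside the interval it takes the value $0$. By~\eqref{variation} we have $2a\leqslant2$.

At a generic level slightly above $t_+$ with an upper bypass, $q_t$ takes the value $n$, and we get $2(n-a-1)\leqslant2$ in the same way. Thus $n\leqslant3$, a contradiction.

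\subsection{The case $t_-=t_+$}
Two special points of $S_{t_-}$ lie in one page. Each of them can be resolved in two ways, which gives four systems of arcs and circles in $F$. Let $C^-$ and $C^+$ be the systems seen just before and just after this page. Let $C^0$ be the system seen between the two special points at a generic level $S$ slightly below $t_-$, and $C^1$ the one seen between them slightly above $t_-$.

All arcs of $C^-$ and $C^+$ are essential, and $C^1$ has an inessential arc. The system $C^0$ contains an arc $\gamma$ that bounds a bypass $E$ together with an arc $\alpha\subset A$.

The systems $C^-$ and $C^+$ are obtained from $C^0$ by surgery along disjoint short \emph{chords} $e^-$ and $e^+$, respectively, and $C^1$ is obtained by both surgeries. For a saddle, the chord has both ends on $C^0$ and the surgery is a band move. For a puncture, the chord joins $C^0$ to the puncture and the surgery is a finger move across it.

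Each inessential arc of $C^0$ contains an end of each chord. Both chords lie outside $E$, since a surgery inside $E$ would leave an inessential arc. Let the block of $S$ that contains the endpoints of $\gamma$ have $2k$ vertices.

\smallskip
\emph{Suppose that $k\geqslant2$.} By Lemma~\ref{two} all $k$ arcs of the block in $C^0$ are inessential. As the chords have at most four ends on $C^0$, we have $k=2$, and both chords join $\gamma$ to the other arc $\gamma'$ of the block. Let $E'$ be the unpunctured disc cut off by $\gamma'$. If it contained $\gamma$, then it would contain the chords, and $C^\pm$ would have inessential arcs. So $E$ and $E'$ are disjoint, and the chords lie outside both.

Extend $e^\pm$ across $E$ and $E'$ to an arc $\bar e^{\,\pm}$ with endpoints on $\partial F$. The two new arcs of $C^\pm$ are parallel to $\bar e^{\,\pm}$, so $\bar e^{\,-}$ and $\bar e^{\,+}$ are essential. A regular neighborhood of $E\cup E'\cup e^-\cup e^+$ is an annulus. Its frontier consists of a circle, an arc parallel to $\bar e^{\,-}$, and an arc parallel to $\bar e^{\,+}$. These are the new components of $C^1$. So all arcs of $C^1$ are essential, a contradiction.

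\smallskip
\emph{Suppose that $k=1$.} Then the second end of each chord lies on $\gamma$, on a circle, or at a puncture. The two chords cannot end on the same circle. Indeed, this circle would be emitted by the arc and then absorbed by it, and $S$ would have a handle.

Let $Y^\pm$ be the arc of the block in $C^\pm$. It cuts off a disc $E\cup\Lambda^\pm$, where the \emph{lobe} $\Lambda^\pm$ is a disc attached to $E$ along a subarc of $\gamma$. The lobe is a neighborhood of $e^\pm$ together with, respectively, the disc enclosed by $e^\pm$ and $\gamma$, the disc bounded by the circle, or the puncture. It contains $w^\pm\geqslant1$ punctures, where $w^\pm$ is the weight of the passage.

Since the chords are disjoint and do not end on the same circle, the lobes are nested or disjoint. If they are nested, then the corresponding arc of $C^1$ is isotopic to $Y^-$ or $Y^+$, and all arcs of $C^1$ are essential. So they are disjoint, and the arc of $C^1$ that cuts off $E\cup\Lambda^-\cup\Lambda^+$ must be inessential. This means that $w^-+w^+=n$. By Lemma~\ref{count} there are at most $2m-n$ other passages. They lead from $Y^+$ to $\varphi(Y^-)$ through essential arcs.

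Choose the numbering so that $[v_1,v_2]$ covers $\alpha$. Shrinking $E$ to $\alpha$ turns $Y^-$ and $Y^+$ into the frontiers of the two lobes, which are disjoint. During this deformation their endpoints slide within $\alpha$, so the lifts keep their terminal lines. Hence (O) gives $x_2(Y^+)\leqslant x_3(Y^-)$. Together with~\eqref{step} and $n\geqslant4$ this yields
\begin{align*}
\varphi x_2(Y^+)&\leqslant x_3(\varphi(Y^-))\leqslant x_{3+2m-n}(Y^+)\\
&\leqslant x_{2m}(Y^+)=T^{m-1}x_2(Y^+).
\end{align*}
By~\eqref{criterion} this contradicts $\tau>m-1$, and the proof of the Key Lemma is complete.

\section{Applications to braids and transversal links}\label{applications}

\subsection{Two axes on one bridge sphere}
The standard bridge sphere $H=P_0\cup P_\pi$ bounds the balls $W_1=\{0\leqslant\theta\leqslant\pi\}$ and $W_2=\{\pi\leqslant\theta\leqslant2\pi\}$. A bridge sphere may be standard for several braids. The next statement shows that a bounded amount of twisting rules this out.

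\begin{prop}\label{axes}
Let $|c(\beta)|>2$. Let $A'\subset H\setminus K$ be a simple closed curve bounding a disc $G\subset H$ such that the homomorphisms $\pi_1(G\setminus K)\to\pi_1(W_j\setminus K)$, $j=1,2$, are surjective. Then $A'$ can be made disjoint from $A$ by an isotopy in $H\setminus K$.
\end{prop}

\begin{proof}
Isotope $A'$ so that it meets $A$ in the least possible number $2k$ of points, and suppose that $k>0$. Then $A'$ meets $P_0$ and $P_\pi$ in systems of essential arcs. We regard them as systems $Y_0$ and $Y_\pi$ in $F$, and put $Y_{2\pi}=\varphi(Y_0)$. We claim that
\begin{equation}\label{overlap}
x_i(Y_\pi)\leqslant x_{i+1}(Y_0)\quad\text{for some }i.
\end{equation}

The universal cover of $W_1\setminus K$ is $\widetilde F\times[0,\pi]$ with the segments over $\partial\widetilde F$ collapsed to points. By surjectivity, the preimage of $G\setminus K$ in it is connected. This preimage consists of \emph{bottom faces} in $\widetilde F\times\{0\}$ and \emph{top faces} in $\widetilde F\times\{\pi\}$, glued along \emph{gaps}, which are the lifts of the components of $G\cap A$. Each gap lies in one bottom face and one top face. A face meets each line in at most one gap, because the arcs issuing from the ends of a gap are essential and separate the face from the rest of the line.

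Join two different gaps on $L_0$ by a shortest sequence of gaps in which any two consecutive ones lie in a common face. The faces used are alternately top and bottom. Let $L_0,L_1,\dots,L_r=L_0$ be the lines that contain these gaps. Consecutive lines are distinct, so $r\geqslant2$.

Suppose that~\eqref{overlap} is false. The bottom face at a gap $[v_i,v_{i+1}]$ meets, besides $L_0$, only lines $X\leqslant x_{i+1}(Y_0)$. The top face meets, besides $L_0$, only lines $X'\geqslant x_i(Y_\pi)$. Hence $X<X'$. By applying deck transformations we see that, for $0<s<r$, the three lines $L_{s-1},L_s,L_{s+1}$ are distinct, and their circular order is determined by whether the face between $L_{s-1}$ and $L_s$ is top or bottom. So this circular order alternates with $s$.

For $s\geqslant1$ let $I_s$ be the open interval of the circular order between $L_s$ and $L_{s+1}$ that does not contain $L_{s-1}$. The alternation means that $L_{s+2}\in I_s$, and therefore $I_{s+1}\subset I_s$. It follows that $L_s\in I_1$ for all $s\geqslant3$. Since $L_0\notin I_1$ and $L_0\ne L_2$, the sequence cannot return to $L_0$. This contradiction proves~\eqref{overlap}.

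The same argument in $W_2$ gives $x_j(Y_{2\pi})\leqslant x_{j+1}(Y_\pi)$ for some $j$. Shifting $i$ by a multiple of $2k$, we may assume that $j<i\leqslant j+2k$. Then
$$\varphi x_j(Y_0)\leqslant x_{j+1}(Y_\pi)\leqslant x_i(Y_\pi)\leqslant x_{i+1}(Y_0)\leqslant x_{j+4k}(Y_0)=T^2x_j(Y_0),$$
which contradicts $\tau>2$.
\end{proof}

\subsection{The Malyutin--Netsvetaev conjecture}

\begin{proof}[Proof of Theorem~\ref{unique}]
Present $K$ also as the closure of $\beta'\in B_n$, with axis $A'$. Two pages of this presentation form an $n$-bridge sphere. By Corollary~\ref{standard} we may assume that it is $H=P_0\cup P_\pi$. Each of the two pages bounded by $A'$, with the punctures removed, is a deformation retract of both $W_1\setminus K$ and $W_2\setminus K$. So Proposition~\ref{axes} applies, and we can move $A'$ into the interior of $P_0$ or $P_\pi$.

Since $A'$ has linking number $n$ with $K$, it encloses all the punctures of that page. Hence $A'$ is isotopic to $A$ in $S^3\setminus K$. The orientations agree because both axes link $K$ positively. Thus $\beta'$ is conjugate to $\beta$.
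\end{proof}

The twist coefficient is monotone with respect to the Dehornoy order, and $c(\Delta^{2j})=j$, see~\cite{Mal}. So the following statement is a special case of Theorems~\ref{index} and~\ref{unique}. Together with the known cases $n\leqslant3$, it is the conjecture of Malyutin and Netsvetaev.

\begin{coro}
Let $n\geqslant4$, and let $\beta\in B_n$ satisfy $\beta\succeq\Delta^{2n}$ or $\beta\preceq\Delta^{-2n}$. Then the closure of $\beta$ has braid index $n$ and is represented by a unique conjugacy class of $B_n$.
\end{coro}

\begin{rem}
In contrast to Theorem~\ref{index}, we do not claim that the bound in Theorem~\ref{unique} is optimal. It cannot be replaced by $|c(\beta)|\geqslant n-2$: the two stabilizations of $\beta_{n-1,n}$ are not conjugate to each other, and both have the same closure as $\beta_{n,n-1}$.
\end{rem}

\subsection{Transversal links}
Denote the exponent sum of a braid by $e$. A braid $\beta'\in B_m$ defines a link $T_{\beta'}$ transverse to the standard contact structure, with self-linking number $e(\beta')-m$. Every transversal link arises in this way up to transversal isotopy, and conjugations and positive stabilizations do not change the transversal type~\cite{Ben}. We use the commutation theorem of Dynnikov and Prasolov in the following form.

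\begin{theo}[\cite{DP}, Section~5]\label{commute}
If braids $\beta_1$ and $\beta_2$ have equivalent closures, then some braid $\beta_3$ is related to $\beta_1$ by conjugations and positive stabilizations and destabilizations, and to $\beta_2$ by conjugations and negative ones.
\end{theo}

\begin{theo}\label{transversal}
Let $n\geqslant4$. If $|c(\beta)|>n-2$, then the maximal self-linking number of $K$ is $e(\beta)-n$. If $|c(\beta)|>n-1$, then every braid attaining this maximum is related to $\beta$ by conjugations and positive stabilizations and destabilizations. In this case $T_\beta$ is, up to transversal isotopy, the only transversal representative of $K$ with maximal self-linking number.
\end{theo}

\begin{proof}
Let $\beta_1\in B_m$ represent $K$. Apply Theorem~\ref{commute} with $\beta_2=\beta$, and let $\beta_3$ have $p$ strands. Then
$$e(\beta_3)-p=e(\beta_1)-m,\qquad e(\beta_3)+p=e(\beta)+n,$$
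and therefore
$$e(\beta_1)-m=e(\beta)-n-2(p-n).$$
By Theorem~\ref{index} we have $p\geqslant n$, which proves the first claim. If $\beta_1$ attains the maximum, then $p=n$, and for $|c(\beta)|>n-1$ the braid $\beta_3$ is conjugate to $\beta$ by Theorem~\ref{unique}.
\end{proof}

K.~Hayden~\cite{Hay} proved that a quasipositive link has at least one quasipositive braid representative with the minimal number of strands. Theorems~\ref{index} and~\ref{unique} turn this into a statement about a given braid.

\begin{coro}
Let $n\geqslant4$ and $|c(\beta)|>n-1$. Then the braid $\beta$ is quasipositive if and only if its closure is a quasipositive link.
\end{coro}

\end{document}
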